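# Retroreflecting hollows and Lyapunov exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simple pole of a quadratic differential sends leaves back, as a square corner sends back light. Grivaux and Hubert conjectured that, in a fixed genus, the Lyapunov exponents of the Hodge bundle over a stratum tend to zero as the number $p$ of poles grows, whatever the orders of the zeros. This was known for principal strata and for strata in which the order of some zero tends to infinity. We prove the conjecture for all strata, with the bound $C_g\,p^{-1/12}$ for the sum of the exponents.

## 1. Introduction

Two mirrors meeting at a right angle return a ray parallel to the path on which it came. Two copies of this corner, glued along their sides, form a cone of angle $\pi$, that is, a simple pole of a quadratic differential. One therefore expects many poles to slow down transport. Delecroix and Zorich [DZ] found this effect in periodic wind-tree billiards with many concave corners. Fougeron [F2] observed it numerically in other families and attributed it to the return of rays at the corners.

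Transport on a flat surface of genus $g$ is measured by the Lyapunov exponents $\lambda_1^+\ge\dots\ge\lambda_g^+\ge0$. The homology class of a typical leaf segment of length $T$ grows like $T^{\lambda_1^+}$. The following conjecture grew out of [GH] and is formulated in [F1].

**Conjecture (Grivaux–Hubert).** *In a fixed genus, the exponents of a stratum admit a bound that depends only on the number of poles and tends to zero as this number grows.*

Fougeron [F1] proved it when the order of some zero tends to infinity. Chen, Möller and Sauvaget [CMS] proved it when all zeros are simple. To our knowledge the general case has remained open, and our aim is to settle it.

The argument resembles Plakhov's construction of retroreflectors [P]. He splits the scattering by a body into the contributions of the hollows on its boundary and that of the exposed convex part. The body becomes a retroreflector when hollows that reverse rays, if necessary a hierarchy of them, leave an exposed part of vanishing weight. Flat surfaces with poles also have hollows, and each of them reverses leaves exactly. There is a similar splitting, in which the exposed weight bounds the exponents. The main work is to show that this weight tends to zero. We do so by comparing with the sphere, where the weights of hollows are explicit.

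Section 2 introduces hollows and their weights. Section 3 collects the cases understood so far. The theorem is stated and proved in Section 4, and three auxiliary statements are proved in the appendix.

## 2. Mathematical preliminaries

The genus $g\ge1$ is fixed. The constants $C$, $c$ and those implied by $O(\cdot)$ depend only on $g$.

### 2.1. Strata

A *signature* is a list $\mu=(d_1,\dots,d_n)$ with $d_j\in\{-1,1,2,\dots\}$ and $\sum d_j=4g-4$. Let $p=p(\mu)$ be the number of entries equal to $-1$; then $p\le n\le 2p+4g$. The stratum $\mathcal Q(\mu)$ consists of the quadratic differentials with labelled singularities of these orders. It has complex dimension $D(\mu)=2g-2+n$.

We always assume $p\ge3$. The stratum is then nonempty [MS2] and connected [L]. Its unit-area locus carries the Masur–Veech probability measure. For this measure put
$$L=L(\mu)=\lambda_1^++\dots+\lambda_g^+\le g .$$

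### 2.2. Weight

By a cylinder we mean a maximal flat cylinder. Its modulus is its height divided by its circumference. Two cylinders of modulus greater than 1 cannot cross, so a surface has at most $3g-3+n$ of them.

**Definition 1.** The *weight* $\gamma$ of an $SL_2(\mathbb R)$-invariant class of cylinders is $2\pi$ times the mean number of cylinders in the class with modulus greater than 1.

By the Siegel–Veech formula, $\gamma=2\pi^2c_{\rm area}$, where $c_{\rm area}$ is the area Siegel–Veech constant of the class. The formula of Eskin, Kontsevich and Zorich [EKZ, Theorem 2] becomes
$$\gamma(\text{all cylinders})=\sigma(\mu)+6L(\mu),\qquad \sigma(\mu)=-\frac14\sum_j\frac{d_j(d_j+4)}{d_j+2}=1-g-\frac12\sum_j\frac{d_j}{d_j+2}. \tag{1}$$
It holds in genus zero as well, with $L=0$. The orders of the zeros add up to $p+4g-4$, so
$$p/3-C\le\sigma(\mu)\le p/2 .$$

### 2.3. Hollow

**Definition 2.** If the core curve of a cylinder bounds a disc in the surface, the disc is called a *hollow* and the cylinder its *neck*. All other cylinders are called *essential*.

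By the Gauss–Bonnet formula, the orders of the singularities in a hollow add up to $-2$.

**Example 1.** Fold one boundary circle of a cylinder onto a segment. The ends of the segment become poles, and we obtain the smallest hollow, the *pocket* of [AEZ].

**Remark 1.** A leaf that enters a hollow can leave only through the neck, parallel to its incoming path and in the opposite sense. The excursion is homotopic to a path in the neck, so it adds nothing to the homology class of the leaf. In the physics of random surfaces such discs are called baby universes.

The *exposed weight* of the $j$-th singularity is
$$e_j=\frac1{d_j+2}-\gamma(\text{necks of hollows containing } j).$$

**Statement 1.** *For every $j$ one has $L\le 4g^2e_j$. The essential cylinders have weight at most $6L$.*

The proof is in Section 5.1. In particular $e_j\ge0$, so
$$\gamma(\text{necks of hollows containing } j)\le1. \tag{2}$$

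### 2.4. Simple hollows

**Definition 3.** A hollow is *simple* if the outer boundary of its neck is a single closed saddle connection, and no other saddle connection outside the hollow is parallel to it. Its *type* is the pair $b=(S,i)$, where $S$ is the set of singularities in the hollow and $i\notin S$ is the zero on the outer boundary of the neck. A hollow, or a type, is *admissible* if at least three poles lie outside it.

**Statement 2.** *The necks of admissible hollows that are not simple have weight $O(1)$.*

The proof is in Section 5.2.

Let $\gamma_\mu(b)$ be the weight of the necks of type $b$. From now on, sums over $b$ run over admissible types. A hollow that is not admissible contains one of the first three poles. Hence (1), (2) and Statements 1 and 2 give
$$\Gamma(\mu):=\sum_b\gamma_\mu(b)=\sigma(\mu)+O(1). \tag{3}$$

To *remove* a hollow of type $b=(S,i)$ from $\mu$, delete $S$ and lower $d_i$ by 2. If the new order is 0, delete $i$ as well. The resulting signature $\mu_b$ has the same genus, and $3\le p(\mu_b)\le p(\mu)-1$.

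Put $Z(\mu)=(D(\mu)-1)!\operatorname{Vol}\mathcal Q(\mu)$, with volumes normalized as in [AEZ, G]. We use Goujard's formula for Siegel–Veech constants [G, Theorem 1], given for genus zero in [AEZ, Section 4]. For simple hollows it reads
$$\gamma_\mu(b)=d_i\,w(S)\,\frac{Z(\mu_b)}{Z(\mu)}\cdot\begin{cases}1,&d_i\ne2,\\ 2D(\mu_b),&d_i=2.\end{cases} \tag{4}$$
The last factor accounts for the marked point left when $d_i=2$. For a pocket, $w(S)=\pi^2$. Otherwise $w(S)=\frac{\pi^2}2\sum_jd_jZ(S_j)$, where $j$ runs over the zeros in $S$ and $S_j$ is the genus-zero signature obtained from $S$ by lowering $d_j$ by 2, any marked point being kept. We need only that $w(S)$ depends neither on the genus nor on the singularities outside $S$.

## 3. Collection of known cases

### 3.1. Sphere

Adjoin $4g$ auxiliary poles to $\mu$. This gives a signature $\mu^+$ of genus zero with $N=n+4g$ singularities. Each admissible type $b=(S,i)$ of $\mu$ also describes a class of cylinders in $\mathcal Q(\mu^+)$, and $(\mu^+)_b=(\mu_b)^+$.

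Athreya, Eskin and Zorich [AEZ, Section 4] computed the weights. With $m=|S|$,
$$\gamma_{\mu^+}(b)=(d_i+1)\,\frac{(m-2)!\,(N-m-3)!}{(N-3)!}. \tag{5}$$
Summing over $i$, the cylinders that separate a set $S$ of total order $-2$ from its complement have weight
$$\gamma^+(S)=\frac{(m-2)!\,(N-m-2)!}{(N-3)!}. \tag{6}$$
This formula is symmetric in $S$ and its complement, and it accounts for all cylinders on almost every surface.

**Example 2.** In $\mathcal Q(1,-1^5)$ there are ten pairs of poles, each of weight $1/3$. The total $10/3$ agrees with (1).

For $b=(S,i)$, let $f(b)$ be the number of poles in $S$ if $|S|\le p^{1/6}$, and let $f(b)=0$ otherwise.

**Statement 3.** *For $p$ large,*
$$\Gamma^+(\mu):=\sum_b\gamma_{\mu^+}(b)=\sigma(\mu)+O(1),\qquad 1-Cp^{-1/12}\le\frac1p\sum_bf(b)\,\gamma_{\mu^+}(b)\le4 .$$

The proof is in Section 5.3. Thus, on the sphere, small hollows leave almost no exposed weight at a pole.

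### 3.2. One large zero

Fougeron [F1] showed that $L=O(1/d)$ if some zero has large order $d$. His bound holds for every Teichmüller curve in the stratum. It corresponds to discarding the hollows in Statement 1, and it gives no decay when the orders stay bounded.

### 3.3. Principal strata

For simple zeros, Chen, Möller and Sauvaget [CMS] expressed $L$ through Hodge integrals and obtained decay of order $p^{-1/2}$. Their computation is specific to these strata.

### 3.4. Covers

The conjecture does not extend to all invariant measures. Delecroix and Zorich [DZ] constructed Teichmüller curves in $\mathcal Q(1^{2m},-1^{2m})$ with $\lambda_1^+=2/3$ for every $m$. A proof must therefore use a special property of the Masur–Veech measure. Ours rests on the product formula (4).

### 3.5. Comparison table

| Source | Zeros | Measure | Size of $L$ |
|---|---|---|---|
| [F1] | one of large order $d$ | Masur–Veech, or any Teichmüller curve | $O(1/d)$ |
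| [CMS] | all simple | Masur–Veech | of order $p^{-1/2}$ |
| [DZ] | all simple, $g=1$ | special Teichmüller curves | $2/3$ |
| Theorem 1 | arbitrary | Masur–Veech | $O(p^{-1/12})$ |

## 4. Arbitrary strata

**Theorem 1.** *For every $g\ge1$ there is a constant $C_g$ such that every stratum of quadratic differentials of genus $g$ with $p\ge3$ simple poles satisfies*
$$\lambda_1^++\dots+\lambda_g^+\le C_g\,p^{-1/12}.$$

**Remark 2.** By (1), it follows that $c_{\rm area}=\sigma(\mu)/2\pi^2+O(p^{-1/12})$. So in any fixed genus the area Siegel–Veech constant is given by the formula for the sphere, up to a vanishing error. The power $1/12$ is presumably not optimal; we do not reach the power $1/2$ known for principal strata.

*Proof.* Since $L\le g$, we may assume that $p$ is large. Averaging Statement 1 over the $p$ poles, and keeping only small simple hollows, we get
$$L\le4g^2\Big(1-\frac1p\sum_bf(b)\,\gamma_\mu(b)\Big). \tag{7}$$

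**Statement 4.** *For $p$ large,*
$$\frac1p\sum_bf(b)\,\gamma_\mu(b)\ \ge\ \frac1p\sum_bf(b)\,\gamma_{\mu^+}(b)-Cp^{-1/12}.$$

By Statements 3 and 4, the bracket in (7) is at most $Cp^{-1/12}$. This proves the theorem. $\square$

*Proof of Statement 4.* Put $U(\mu)=Z(\mu)/Z(\mu^+)$. Apply (4) to $\mu$ and to $\mu^+$, and note that $D(\mu_b^+)=D(\mu_b)+2g$. The factor $d_iw(S)$ cancels, and
$$\gamma_\mu(b)=\theta_b\,\gamma_{\mu^+}(b)\,\frac{U(\mu_b)}{U(\mu)},\qquad|\log\theta_b|\le\frac{2g}{p(\mu_b)}. \tag{8}$$
Here $\theta_b=D(\mu_b)/(D(\mu_b)+2g)$ if $d_i=2$, and $\theta_b=1$ otherwise.

**Statement 5.** *For every signature $\mu$ of genus $g$ with $p\ge3$ poles, $p^{-C}\le U(\mu)\le p^C$.*

We postpone its proof. The plan is to remove many hollows in succession. The ratios in (8) then telescope, and by Statement 5 they cost only a power of $p$, which is too little to change the statistics of the removed hollows. The removals also nearly commute, so the first hollow has the same statistics as the others. This is a quantitative version of the classical exchangeability proof of the Choquet–Deny theorem.

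Put
$$k=\lfloor p^{7/20}\rfloor,\qquad R=p^{9/20},\qquad\varepsilon=p^{-1/12}.$$

**The random sequence.** Start from $\mu_0=\mu$. Given $\mu_{j-1}$, choose one of its admissible types $b_j=(S_j,i_j)$ with probability $\gamma_{\mu_{j-1}}(b_j)/\Gamma(\mu_{j-1})$. Let $\mu_j$ be the result of removing it; the remaining singularities keep their labels. Stop after $k$ steps, or as soon as $\sum|S_j|$ exceeds $R$.

Each step changes $\sigma$ by $O(|S_j|)$. By (3), at every step that is made,
$$\Gamma(\mu_{j-1})=\Gamma(\mu)\big(1+O(R/p)\big)\ge cp. \tag{9}$$

Call the sequence *good* if it has $k$ steps, $\sum|S_j|\le R$, and no $S_j$ contains any of the points $i_1,\dots,i_k$.

By (2) and (9), the conditional probability that $S_j$ contains a given singularity is at most $C/p$. Hence $\mathsf E|S_j|\le C$, and the total size exceeds $R$ with probability at most $Ck/R$. The set $S_j$ cannot contain $i_l$ for $l\ge j$. The probability that some $S_j$ contains an earlier $i_l$ is at most $Ck^2/p$. Therefore
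$$\mathsf P(\text{not good})\le Cp^{-1/10}. \tag{10}$$

**Symmetry.** In a good sequence the sets $S_j$ are disjoint and their singularities have their original orders. So every $b_j$ is an admissible type of $\mu$ itself. Any permutation of a good sequence is good and leads to the same $\mu_k$. Indeed, the only further requirement is that a zero of order $d$ used $u$ times satisfy $d-2(u-1)\ge1$, and this does not depend on the order of the steps.

Let $d'_j$ be the order of $i_j$ in $\mu_{j-1}$. The signature $\mu_{j-1}^+$ has between $N-2R$ and $N$ singularities. By (5),
$$\gamma_{\mu_{j-1}^+}(b_j)=\frac{d'_j+1}{d_{i_j}+1}\,\gamma_{\mu^+}(b_j)\,e^{O(|S_j|R/p)} .$$
The product
$$\rho=\prod_{j=1}^k\frac{d_j'+1}{d_{i_j}+1}$$
is at most 1. It depends only on how often each zero is used.

Let $P(b)=\gamma_{\mu^+}(b)/\Gamma^+(\mu)$, a probability distribution on the admissible types of $\mu$. By (3) and Statement 3, $\Gamma(\mu)=\Gamma^+(\mu)+O(1)$. Combining this with (8), (9) and $k\le R$, we find that a good sequence has probability
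$$\mathsf P(b_1,\dots,b_k)=e^{O(R^2/p)}\,W(b_1,\dots,b_k),\qquad W=\rho\,\frac{U(\mu_k)}{U(\mu)}\prod_{j=1}^kP(b_j). \tag{11}$$
The function $W$ is symmetric, and $R^2/p=p^{-1/10}$. Write $\bar f=\frac1k\sum_jf(b_j)$. Since $f\ge0$, it follows that
$$\mathsf E f(b_1)\ge(1-Cp^{-1/10})\,\mathsf E\big[\bar f;\ \text{good}\big]. \tag{12}$$

**Concentration.** Put $a=\sum_bP(b)f(b)$. By Statement 3, $c\le a\le C$. Since $f\le p^{1/6}$, we also have $\sum_bP(b)f(b)^2\le Cp^{1/6}$.

For a nonnegative random variable $\xi$ and $t\ge0$,
$$\mathsf Ee^{-t\xi}\le\exp\big(-t\,\mathsf E\xi+t^2\,\mathsf E\xi^2/2\big).$$
So for $k$ independent types with law $P$, the event $\bar f<a-\varepsilon$ has probability at most
$$\exp\big(-ck\varepsilon^2p^{-1/6}\big)\le\exp\big(-cp^{1/60}\big).$$
By Statement 5, $W\le p^C\prod_jP(b_j)$. Thus (11) gives, for our random sequence,
$$\mathsf P\big(\text{good and }\bar f<a-\varepsilon\big)\le p^C\exp\big(-cp^{1/60}\big).$$
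Together with (10) and (12), this yields $\mathsf Ef(b_1)\ge a-C\varepsilon$. Finally,
$$\frac1p\sum_bf(b)\gamma_\mu(b)=\frac{\Gamma(\mu)}p\,\mathsf Ef(b_1)\ge\frac{\Gamma^+(\mu)}p\,a-C\varepsilon=\frac1p\sum_bf(b)\gamma_{\mu^+}(b)-C\varepsilon .$$
This proves Statement 4. $\square$

*Proof of Statement 5.* Sum (8) over $b$:
$$U(\mu)=\frac{\Gamma^+(\mu)}{\Gamma(\mu)}\sum_bP(b)\,\theta_b\,U(\mu_b).$$
For $p$ above some threshold $p_0=p_0(g)$, the factor in front is $1+O(1/p)$. Consequently
$$|\log U(\mu)|\le\max_b\Big(|\log U(\mu_b)|+\frac{C'}{p(\mu_b)}\Big),$$
with $C'$ depending only on $g$.

Up to relabelling, there are finitely many signatures of genus $g$ with $3\le p\le p_0$. Their strata are nonempty, so $|\log U|\le C''$ on them. Since $3\le p(\mu_b)<p(\mu)$, induction on $p$ gives
$$|\log U(\mu)|\le C''+C'\sum_{j<p}\frac1j\le C\log p .\qquad\square$$

## 5. Appendix

### 5.1. The exposed weight

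*Proof of Statement 1.* First we replace the Masur–Veech measure by the invariant measure of a Teichmüller curve $T$ in the stratum. After a finite base change, the completion of $T$ carries a stable family of curves with $n$ sections. Let $-\chi$ be the Euler characteristic of the uncompleted curve. Let $\mathcal H$ be the Hodge bundle and $\psi_j$ the cotangent line along the $j$-th section. By [CM, Section 4],
$$\deg\mathcal H=\frac{\chi L}2,\qquad\deg\psi_j=\frac\chi{d_j+2}.$$

The nodes of the fibres over the cusps are the pinched cores of cylinders. Suppose that the monodromy at a cusp twists a given cylinder $t$ times. Then its node contributes $t$ to the intersection number with the corresponding boundary divisor of $\overline{\mathcal M}_{g,n}$. The horoball on which this cylinder has modulus greater than 1 has a quotient of hyperbolic area $t$, while $T$ has area $2\pi\chi$. Hence the intersection number with each boundary divisor equals $\chi$ times the weight of the corresponding cylinders.

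Forget all sections but the $j$-th, stabilize, and let $\psi$ be the cotangent line along the remaining section. The standard comparison formula is
$$\psi_j=\psi+\sum_{S\ni j}\delta_{0,S},$$
where $\delta_{0,S}$ is the divisor on which the points of $S$ lie on a rational tail [ACG, Chapter XVII]. It gives $\deg\psi=\chi e_j$.

Following [F1], filter $\mathcal H$ by the order of vanishing along the section. A nonzero holomorphic 1-form vanishes to order at most $2g-2$. So the $g$ nonzero quotients are line bundles, each with a nonzero map to some $\psi^{\otimes a}$, $1\le a\le2g-1$. As $\deg\mathcal H\ge0$, we obtain $\deg\psi\ge0$ and $\deg\mathcal H\le2g^2\deg\psi$. This says that $L\le4g^2e_j$.

The essential cylinders correspond to the nodes that survive in $\overline{\mathcal M}_g$, or in $\overline{\mathcal M}_{1,1}$ if $g=1$. By Noether's formula and Arakelov's positivity theorem, these nodes contribute at most $12\deg\mathcal H$ [ACG, Chapters XIII–XIV]. Their weight is therefore at most $6L$.

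Now choose Teichmüller curves whose measures converge weakly to the Masur–Veech measure. They exist by [EMM, Theorem 2.3] and the density of square-tiled surfaces. By the Kontsevich–Forni formula, $L$ is the integral of a bounded continuous function [EKZ], so it converges. A cylinder persists under small deformations. Hence the number of cylinders of modulus greater than 1 in either of our two topological classes is lower semicontinuous. Both inequalities bound such a weight from above, so they pass to the limit. $\square$

### 5.2. Hollows that are not simple

*Proof of Statement 2.* Cut a generic surface along all saddle connections parallel to a neck. Masur and Zorich [MZ, Theorems 1 and 2] describe the resulting pieces. On the outer side of the neck lies a chain, possibly empty, of pieces with trivial linear holonomy, each bounded by two saddle connections. The chain ends in one of two ways:

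1. with a piece of nontrivial holonomy bounded by one saddle connection;
2. with a cycle of pieces of trivial holonomy, which may pass through the neck itself.

A piece of trivial holonomy has no pole in its interior. A pole on a cut is the end of a saddle connection that borders the same piece on both sides, and this saddle connection must form the whole cycle. So in the second case there are at most two poles outside the hollow.

For an admissible hollow we are thus in the first case. If the hollow is not simple, the chain is nonempty. Let $Y$ be its piece adjacent to the neck. It is not a cylinder, since the neck is maximal. Its cone angles are at least $2\pi$ and its boundary angles at least $\pi$. By the Gauss–Bonnet formula, $Y$ has positive genus and has one of finitely many types, depending only on $g$.

Fix a small $\eta>0$. Call $Y$ *thick* if the neck is shorter than $\eta$ and $Y$ contains no saddle connection shorter than $2\eta$ other than its boundary ones.

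**A surface has at most $2g$ necks with a thick piece.** Suppose that a saddle connection shorter than $\eta$ meets the interior of a thick piece $Y$. Take one of its segments in $Y$, and extend the ends along the boundary to the nearest singular points. The resulting path is shorter than $2\eta$.

The completion of $Y$ is nonpositively curved with geodesic boundary, so geodesics are unique in their homotopy classes. The geodesic homotopic to our path therefore cannot lie in the boundary. It contains an interior saddle connection shorter than $2\eta$, contrary to thickness.

So the boundary of one thick piece never enters another, and two thick pieces either coincide or are disjoint. Each has positive genus, so there are at most $g$ of them. Each borders at most two necks.

**For a suitable $\eta=\eta(g)$, at least half of the short necks have a thick piece.** Allow all areas, and use the probability measure with density proportional to $e^{-\text{area}}$ in period coordinates. Fix the combinatorial type of the cutting. The period coordinates consist of the holonomy $v$ of the neck and separate coordinates for each piece, and area is additive.

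Given $v$, the pieces are therefore independent. The area of the neck is exponential with mean 1, and the law of $Y$ depends only on $v$ and the type of $Y$. By $SL_2(\mathbb R)$-invariance, the intensity of $v$ is a multiple of Lebesgue measure. If $\gamma$ is the weight to be estimated, the mean number of the necks in question with $|v|<\eta$ is thus $\eta^2\gamma/2\pi$.

For each type of $Y$, fix one stratum in which it occurs. In that stratum, the surfaces with two nonparallel saddle connections shorter than $2\eta$ have measure $o(\eta^2)$; see [MS1, EMZ, MZ]. All but a fraction $O(\eta^2)$ of the necks with $|v|<\eta$ have modulus greater than 1, and a surface has boundedly many of those. Hence the conditional probability that $Y$ is thick, given $|v|<\eta$, tends to 1 as $\eta\to0$.

This probability depends only on the type of $Y$. Choose $\eta$ so that it is at least $1/2$ for all the finitely many types. The two claims give $\eta^2\gamma/4\pi\le2g$. $\square$

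### 5.3. Hollows on the sphere

*Proof of Statement 3.* Fix a pole $x$ of $\mu^+$, and arrange the other $N-1$ singularities in uniformly random order. Their orders are at least $-1$ and add up to $-3$. Let $\tau$ be the first time at which the partial sum equals $-1$. Let $\mathbf S$ consist of $x$ and the first $\tau$ singularities.

Take a set $S\ni x$ of size $m$ and total order $-2$. By the cycle lemma [DM], exactly $(m-2)!$ arrangements of $S\setminus\{x\}$ first reach $-1$ at their last step. Therefore
$$\mathsf P(\mathbf S=S)=\frac{(m-2)!\,(N-m)!}{(N-1)!}.$$
Comparing with (6), we obtain for $m\le N/2$
$$\mathsf P(\mathbf S=S)\le\gamma^+(S)\le4\,\mathsf P(\mathbf S=S). \tag{13}$$

**The total weight.** If a cylinder separates two given poles, its smaller side contains one of them. By (13), such cylinders have weight at most 8. Consider the $4g$ auxiliary poles together with three poles of $\mu$. A cylinder that separates no two of these belongs to an admissible type. So by (1), $\Gamma^+(\mu)$ differs by $O(1)$ from $\sigma(\mu^+)=\sigma(\mu)+3g$. This is the first assertion.

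**The upper bound.** Sum the upper bound in (13) over $S$, and average over the poles $x$ of $\mu$. This gives $\frac1p\sum_bf(b)\gamma_{\mu^+}(b)\le4$.

**The lower bound.** Put $s=\lfloor p^{1/6}\rfloor$. The first $s$ singularities include an auxiliary pole with probability $O(s/p)$. If they do not, and $\tau<s$, then $\mathbf S$ is the set of an admissible type counted by $f$. By (13), it suffices to show that $\mathsf P(\tau\ge s)\le Cs^{-1/2}$.

At a cost of $O(s^2/p)$ we may draw the singularities independently, with replacement. Let $J$ be one plus the order of a draw. Then $J\in\{0,2,3,\dots\}$ and $\mathsf EJ\le1$. The function $\varphi(z)=\mathsf Ez^\tau$ satisfies $\varphi=z\,\mathsf E\varphi^J$.

For $0\le t\le1$ and $j\ge2$,
$$(1-t)^j-1+jt=t\sum_{l<j}\big(1-(1-t)^l\big)\ge(j-1)t^2\ge jt^2/2 ,$$
and for $j=0$ both ends vanish. It follows that $\mathsf E(1-t)^J\ge1-t+t^2/2$. Taking $t=1-\varphi$ gives
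$$(1-\varphi(z))^2\le\frac{2(1-z)}z .$$
With $z=1-1/s$ we conclude that
$$\mathsf P(\tau\ge s)\le\frac{1-\varphi(z)}{1-z^s}\le Cs^{-1/2}\le Cp^{-1/12}.\qquad\square$$
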